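# Privately Learning Arbitrary Distributions by Tests

Claude

*Autonomous unpublished manuscript*

## Abstract

How accurately can a distribution be estimated under central differential privacy, and what does it cost not to know its regularity? We answer both questions, up to universal constants, for every statistical model under pure $\epsilon$-differential privacy with $\epsilon\le1$. The loss is a clipped Hellinger distance. It is the Hellinger distance at $\epsilon=1$, and its square is equivalent to $\epsilon$ times the total variation for errors above $\epsilon$. First, we characterize all attainable error guarantees, including those that vary with the unknown distribution, by one packing inequality. In particular, the private minimax rate solves a local entropy equation, with no assumption on the model. Second, we show that adaptation over any nested family of models is free, and we prove a general model selection inequality. On the hypercube, it gives one private estimator that is minimax in $L^1$ over all anisotropic smoothness classes, with no logarithmic loss.

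## 1 Introduction

Statistics computed from personal records can reveal those records (Dinur & Nissim, 2003). Differential privacy (Dwork et al., 2006) provably limits this leak, at some cost in accuracy.

Let $X_1,\dots,X_n$ be i.i.d. with an unknown distribution $P$ in a model $\mathcal M$. A trusted curator must release a private estimate of $P$. Lalanne & Gadat (2024) found the optimal rate for Sobolev balls on the hypercube, and attained it without knowing the smoothness, up to polylogarithmic factors. Their analysis, like most sharp results in this area, is tied to a particular model.

We ask which property of a model determines its private rate, and which families of models allow adaptation. Canonne et al. (2019) settled the case of two distributions, and observed that a general characterization of the cost of privacy remained far off. We give one for density estimation. Define

$$h_\epsilon^2(P,Q)=\int\min\big\{(\sqrt p-\sqrt q)^2,\ \epsilon|p-q|\big\}.$$

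**Main result** (Theorem 5.3). *Fix any model and any desired accuracy $r(P)$ for each of its elements. Up to universal factors on $n$ and $r$, an $\epsilon$-private estimator with $h_\epsilon$-error $r(P)$ exists if and only if the following holds: among any distributions of the model whose accuracy balls are separated, at most $e^{ns^2}$ lie within distance $s$ of any one of them, for every $s$.*

### 1.1 Related work

**Table 1.** Comparison with earlier work.

| Work | Models | Loss | Matching lower bound | Adaptivity |
|---|---|---|---|---|
| Lalanne & Gadat (2024) | Sobolev balls | $L^2$ | yes | polylogarithmic loss |
| Cai et al. (2025) | Besov balls, $d=1$ | $L^2$, pointwise | yes | logarithmic loss |
| Canonne et al. (2019) | any two distributions | testing | yes | – |
| Bun et al. (2019) | any with a finite cover | total variation | at constant error | – |
| **This work** | **any** | $h_\epsilon$ | **always** | **characterized** |

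**Statistics and differential privacy.** The two-point sample complexity of Canonne et al. (2019) is equivalent to $1/h_\epsilon^2$. We borrow their idea of treating moderate and extreme likelihood ratios separately. Suresh (2020) studies robust Hellinger tests and their private versions. For many hypotheses, lower bounds come from packing (Hardt & Talwar, 2010) and from private Fano inequalities (Acharya et al., 2021). The latter use the Kullback–Leibler divergence and the total variation separately, which can be loose even for two hypotheses.

**Unconstrained density estimation.** Le Cam (1973) and Birgé (1983, 2006) bound the Hellinger risk of any model by testing between the points of a net. Matching lower bounds need further assumptions (Yang & Barron, 1999; Jia et al., 2023). Our estimator follows this tradition. Its test statistic is a clipped version of that of Baraud & Birgé (2018), and its randomization resembles their $\rho$-posterior (Baraud & Birgé, 2020).

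**Density estimation with differential privacy.** Smoothness classes were studied by Wasserman & Zhou (2010), Barber & Duchi (2014) and Lalanne et al. (2023). For general models, Bun et al. (2019) and Aden-Ali et al. (2021) apply the exponential mechanism to pairwise tests. They reach total variation $\alpha$ with $O(H/\alpha^2+H/(\alpha\epsilon))$ samples, where $H$ is the global entropy, and the general lower bound is of order $H/\epsilon$. Afzali et al. (2026) prove that every learnable class is learnable under approximate privacy, without matching rates.

**Adaptive estimation.** Weighted model selection goes back to Barron et al. (1999). Under privacy, Lalanne & Gadat (2024) divide the budget among candidate estimators. Cai et al. (2025) state a logarithmic price for adaptation in $L^2$, including with a single curator. For the losses studied here, adaptation to smoothness has no such price.

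**Under local privacy.** Without a curator the rates are different (Duchi et al., 2018; Butucea et al., 2020). We do not treat that setting.

### 1.2 Contributions

**A characterization for every model.** Theorem 5.3 describes all attainable guarantees. It gives the minimax rate of every model (Corollary 5.4) and the sample complexity of testing among any finite family (Corollary 5.5).

**Adaptivity.** Guarantees on countably many models can be merged without dividing the privacy budget (Theorem 6.1). For nested models this is free (Corollary 6.2).

**Smooth densities on the hypercube.** One estimator adapts in $L^1$ to anisotropic smoothness and to an unknown set of relevant variables (Theorem 6.4).

**Scope.** The characterization concerns pure privacy, and its analogue for concentrated privacy is false (Section 5.4). It covers the Hellinger loss at fixed $\epsilon$ and the $L^1$ loss at errors above $\epsilon$. Section 5.3 treats $L^1$ at every $\epsilon$ for robust estimators, and all metric losses at high confidence. We do not characterize the $L^2$ risk at constant confidence. The estimators are not computationally efficient, and constants are not optimized.

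### 1.3 Notations

The sample space $\mathcal X$ is any measurable space. A *model* is any nonempty set of distributions on $\mathcal X$. Lowercase letters denote densities with respect to a measure dominating the distributions at hand. We write $Q\phi=\int\phi\,dQ$, $\|P-Q\|_1=\int|p-q|$ and $h^2(P,Q)=\int(\sqrt p-\sqrt q)^2$. The Hamming distance between datasets is $\mathrm{ham}$. The closed ball for the metric in use is $B(Q,s)$.

An *estimator* is a Markov kernel from $\mathcal X^n$ to distributions, for which balls of the loss are events. The probability $\mathbb P_P$ covers both the sample and the estimator's randomness. Throughout, $\epsilon\in(0,1]$.

## 2 Differential privacy

**Definition 2.1** (Dwork et al., 2006). A mechanism $M$ is $\epsilon$-DP if $\mathbb P(M(\mathbf x)\in A)\le e^\epsilon\,\mathbb P(M(\mathbf y)\in A)$ for every event $A$, whenever $\mathrm{ham}(\mathbf x,\mathbf y)\le1$.

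Allowing an additive $\delta$ gives $(\epsilon,\delta)$-DP. An $\epsilon$-DP mechanism is $\epsilon^2/2$-zero-concentrated differentially private, or zCDP (Bun & Steinke, 2016). Our upper bounds therefore hold for these notions too.

**Lemma 2.2** (Exponential mechanism; McSherry & Talwar, 2007). *Let $S$ be finite. Suppose that changing one observation changes each score $\Gamma(Q)$, $Q\in S$, by at most $\epsilon/2$. Then drawing $Q$ with probability proportional to $e^{-\Gamma(Q)}$ is $\epsilon$-DP.*

Set $w(p,q)=(\sqrt q-\sqrt p)/(\sqrt q+\sqrt p)$, with $0/0=0$. Since $|p-q|\,|w(p,q)|=(\sqrt p-\sqrt q)^2$,

$$h_\epsilon^2(P,Q)=\int|p-q|\min\{|w(p,q)|,\epsilon\}.\tag{1}$$

To handle the $L^1$ loss, we also use

$$t_\epsilon(P,Q)=\varphi(\|P-Q\|_1),\qquad\varphi(u)=\min\{u,\sqrt{\epsilon u}\}.$$

**Lemma 2.3.** *Both $h_\epsilon$ and $t_\epsilon$ are metrics bounded by $\sqrt2$, and*

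$$\max\{\sqrt\epsilon\,h,\ t_\epsilon/3\}\ \le\ h_\epsilon\ \le\ \min\{h,\ \sqrt{\epsilon\|\cdot\|_1}\}.$$

*Proof.* See Appendix A.

Thus $h_1=h$, and $h_\epsilon^2$ is within a factor $9$ of $\epsilon\|P-Q\|_1$ when $\|P-Q\|_1\ge\epsilon$. Unless stated otherwise, $\Delta$ denotes either $h_\epsilon$ or $t_\epsilon$.

## 3 (Private) testing estimators

### 3.1 Explicit construction

Fix a finite nonempty set $S$ of distributions. For $Q,Q'\in S$, let

$$\phi_{QQ'}=\begin{cases}\max\{-\epsilon,\min\{w(q,q'),\epsilon\}\}&\text{if }\Delta=h_\epsilon,\\[2pt] \min\{\|Q-Q'\|_1,\epsilon\}\,\operatorname{sign}(q'-q)&\text{if }\Delta=t_\epsilon.\end{cases}$$

The evidence for $Q'$ against $Q$ is

$$T_{QQ'}=\frac18\sum_{i=1}^n\Big(\phi_{QQ'}(X_i)-\frac{Q\phi_{QQ'}+Q'\phi_{QQ'}}2\Big).$$

It satisfies $T_{Q'Q}=-T_{QQ'}$. The estimator $\hat P_S$ equals $Q\in S$ with probability proportional to $e^{-\Gamma(Q)}$, where $\Gamma(Q)=\max_{Q'\in S}T_{QQ'}$.

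### 3.2 General utility

**Lemma 3.1.** *For every distribution $P$ and all $Q,Q'\in S$,*

$$\mathbb E_Pe^{T_{QQ'}}\le\exp\Big(\tfrac32n\Delta^2(P,Q)-\tfrac1{32}n\Delta^2(Q,Q')\Big).$$

*Proof.* See Appendix B.1.

**Definition 3.2.** A finite set $S$ is *$N$-thin* if $|S\cap B(Q,s)|\le e^{Ns^2}$ for all $Q\in S$ and $s\ge0$.

**Theorem 3.3** (Utility of $\hat P_S$). *If $S$ is $N$-thin and $n\ge512N$, then for every distribution $P$ and every $\xi\ge0$,*

$$\mathbb P_P\Big(\Delta(\hat P_S,P)>15\,\Delta(P,S)+12\sqrt{\xi/n}\Big)\le\frac{e^{-\xi}}{15}.$$

*Proof.* See Appendix B.2.

### 3.3 Privacy guarantees

**Theorem 3.4** (Privacy of $\hat P_S$). *For every finite $S$, the estimator $\hat P_S$ is $\epsilon$-DP.*

*Proof.* Since $|\phi_{QQ'}|\le\epsilon$, one observation moves each $T_{QQ'}$, and hence each $\Gamma(Q)$, by at most $\epsilon/4$. Apply Lemma 2.2. ∎

## 4 Upper bounds for arbitrary models

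### 4.1 Admissible radii

A *radius* on $\mathcal M$ is a function $r:\mathcal M\to(0,\infty)$ with $\inf r>0$. It is *attainable with $n$ samples* if some $\epsilon$-DP estimator satisfies

$$\mathbb P_P\big(\Delta(\hat P,P)\le r(P)\big)\ge3/4\qquad\text{for all }P\in\mathcal M.$$

Constant radii express minimax guarantees, and other radii express adaptive ones.

**Definition 4.1.** A set $F\subset\mathcal M$ is *$r$-separated* if $\Delta(P,P')>r(P)+r(P')$ for all distinct $P,P'\in F$. The radius $r$ is *$N$-admissible* if every finite $r$-separated set is $N$-thin.

### 4.2 Implications for the bias

The next lemma is a version of Vitali's covering argument.

**Lemma 4.2.** *Let $\Delta$ be any bounded metric. If $r$ is $N$-admissible, there is an $N$-thin set $S\subset\mathcal M$ with $\Delta(P,S)\le3r(P)$ for all $P\in\mathcal M$.*

*Proof.* See Appendix C.

### 4.3 Estimation upper bound

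Combining Lemma 4.2 with Theorems 3.3 and 3.4 gives the following bound. It also covers distributions outside the model.

**Theorem 4.3.** *Let $r$ be $N$-admissible and $n\ge512N$. There is an $\epsilon$-DP estimator $\hat P_S$, with $S\subset\mathcal M$, such that for every distribution $P$ and every $\xi\ge0$, with probability at least $1-e^{-\xi}/15$,*

$$\Delta(\hat P_S,P)\le\inf_{P'\in\mathcal M}\big\{15\,\Delta(P,P')+45\,r(P')\big\}+12\sqrt{\xi/n}.$$

## 5 Lower bounds and minimax optimality

### 5.1 Quantitative lower bound

Fano's inequality requires control of the Kullback–Leibler divergence, which may be infinite between nearby distributions. Privacy removes this obstacle.

**Lemma 5.1** (Private change of measure). *For every $\epsilon$-DP mechanism $M$, every event $A$ and all distributions $P,Q$,*

$$\mathbb P_P(M\in A)^2\le e^{130\,nh_\epsilon^2(P,Q)}\ \mathbb P_Q(M\in A).$$

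*Proof.* See Appendix D.1.

**Lemma 5.2.** *Let $M$ be $\epsilon$-DP, and let $P_1,\dots,P_k$ lie in an $h_\epsilon$-ball of radius $s$. If there are disjoint events $A_j$ with $\mathbb P_{P_j}(M\in A_j)\ge3/4$, then $k\le e^{780ns^2}$.*

*Proof.* Let $Q$ be the center of the ball. Summing Lemma 5.1 over $j$ gives $9k/16\le e^{130ns^2}$. For $k\ge2$, we have $k^{1/6}\le9k/16$. ∎

**Theorem 5.3** (All attainable guarantees). *Let $r$ be a radius on any model. Take $\Delta=h_\epsilon$, or take $\Delta=t_\epsilon$ and assume $r\ge\epsilon$.*

1. *If $r$ is attainable with $n$ samples, then $r$ is $780n$-admissible.*
2. *If $r$ is $N$-admissible, then $45r$ is attainable with any $n\ge512N$ samples.*

*Proof.* See Appendix D.2.

With $\Delta=t_\epsilon$, this characterizes all attainable $L^1$ guarantees that are at least $\epsilon$.

### 5.2 The minimax rate of every model

Take $\Delta=h_\epsilon$, and let $R_{n,\epsilon}(\mathcal M)$ be the infimum of the attainable constant radii. Let $\Pi(s)$ be the supremum, over $Q\in\mathcal M$, of the sizes of subsets of $\mathcal M\cap B(Q,s)$ whose pairwise distances exceed $s/2$. With $\sup\emptyset=0$, put

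$$\delta_N=\sup\{s>0:\ \log\Pi(s)>Ns^2\}.$$

**Corollary 5.4** (Private Le Cam equation). *For every model, every $n$ and every $\epsilon\le1$,*

$$\tfrac14\,\delta_{780n}\ \le\ R_{n,\epsilon}(\mathcal M)\ \le\ 15\,\delta_{n/700}.$$

**Corollary 5.5** (Testing many hypotheses). *Let $\mathcal M$ be finite, with at least two elements, and let*

$$N^*=\max_{Q\in\mathcal M,\ s>0}\frac{\log|\mathcal M\cap B(Q,s)|}{s^2}.$$

*The number of samples needed to identify $P\in\mathcal M$ with probability $3/4$ under $\epsilon$-DP lies between $N^*/780$ and $\lceil512N^*\rceil$.*

*Proofs.* See Appendix D.3.

### 5.3 Other losses

At high confidence, every metric loss reduces to a modulus of continuity, in the spirit of Donoho & Liu (1991). For a pseudometric $\ell$, let

$$\omega_\ell(s)=\sup\{\ell(P,Q):\ P,Q\in\mathcal M,\ h_\epsilon(P,Q)\le s\}.$$

**Corollary 5.6.** *Let $\xi>\max\{2,n\delta_{n/700}^2\}$. The best $\ell$-error that an $\epsilon$-DP estimator can guarantee on $\mathcal M$ with probability $1-e^{-\xi}$ lies between $\frac12\omega_\ell\big(\frac1{13}\sqrt{\xi/n}\big)$ and $\omega_\ell\big(27\sqrt{\xi/n}\big)$.*

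*Proof.* See Appendix D.3.

For robust estimators, we can identify the extra cost of privacy in $L^1$ at every $\epsilon$. Let $\mathcal X$ be standard Borel, and allow universally measurable kernels. Call $\hat P$ *$(r,\kappa)$-robust* if each $P\in\mathcal M$ has an event $G_P$ with $P^{\otimes n}(G_P)\ge5/6$ such that, for all $\mathbf x\in G_P$ and all $\mathbf y\in\mathcal X^n$,

$$\mathbb P\Big(\|\hat P(\mathbf y)-P\|_1\le r(P)+\frac\kappa n\,\mathrm{ham}(\mathbf x,\mathbf y)\Big)\ge\frac9{10}.$$

Call a finite set $S$ *$K$-spread* if each $L^1$-ball of radius $u$ centered in $S$ contains at most $e^{Ku}$ of its points.

**Theorem 5.7.**

1. *If an $\epsilon$-DP estimator is $(r,\kappa)$-robust, there is a $780n\epsilon$-spread set $S$ with $\operatorname{dist}_1(\cdot,S)\le9r$ on $\mathcal M$.*
2. *If some estimator, private or not, is $(r,\kappa)$-robust and $S$ is $n\epsilon/(16\kappa)$-spread, then some $\epsilon$-DP estimator is $\big(4r+5\operatorname{dist}_1(\cdot,S),\,4\kappa\big)$-robust with the same $n$.*

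*Proof.* See Appendix D.4. The second part uses the robustness-to-privacy transformation of Hopkins et al. (2023) and Asi et al. (2023).

### 5.4 Qualitative implications

- **The privacy parameter.** At $\epsilon=1$, Le Cam's entropy bound is the private Hellinger rate of every model, up to the constants above. Privacy at that level thus costs only constant factors in every model where this bound is sharp without privacy.

- **One family of estimators suffices.** In $h_\epsilon$, any private estimator is matched within a factor $45$ by some $\hat P_S$ that uses a constant multiple of its sample size. That estimator also takes values in the model, tolerates misspecification and has sub-Gaussian deviations.

- **The role of pure privacy.** Compare $K$ point masses with the $K$ densities $1+\frac12\cos(2\pi jx)$, $1\le j\le K$, on $[0,1]$. In both models all Hellinger distances are of order one, so both need order $\log K$ samples under $1$-DP. By Fano's inequality, the second needs that many even without privacy. The first needs one sample without privacy, and $O(\sqrt{\log K})$ under $1$-zCDP, using a histogram with Gaussian noise. So no such metric characterization holds in those two settings.

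## 6 Adaptivity

### 6.1 Private selection without dividing the budget

A first approach would compute one private estimator per model and then select among them. This divides the budget. We instead merge the radii before seeing the data, and run a single mechanism.

**Theorem 6.1.** *For $m$ in a countable set, let $r_m$ be $N$-admissible on $\mathcal M_m$, and let $\sum_me^{-\gamma_m}\le1$. Then*

$$r(P)=\min_{m:\,P\in\mathcal M_m}\max\Big\{r_m(P),\sqrt{\gamma_m/N}\Big\}$$

*is $5N$-admissible on $\bigcup_m\mathcal M_m$. In particular, for $\Delta=h_\epsilon$, if each $r_m$ is attainable with $n$ samples, then $45r$, with $N=780n$, is attainable with $2\cdot10^6n$ samples.*

**Corollary 6.2** (Nested models). *Take $\Delta=h_\epsilon$. Let $(\mathcal M_\theta)$ be any family totally ordered by inclusion, and let the constant $r_\theta$ be attainable on $\mathcal M_\theta$ with $n$ samples. Then one $\epsilon$-DP estimator with $2\cdot10^6n$ samples attains $90\max\{r_\theta,n^{-1/2}\}$ on every $\mathcal M_\theta$.*

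*Proofs.* See Appendix E.1.

### 6.2 Linear models and the hypercube

**Theorem 6.3** (Oracle inequality). *Let $(V_m)$ be countably many subspaces of $L^1(\mu)$, of finite dimensions $D_m\ge1$, and let $\sum_me^{-\gamma_m}\le1$. There is an $\epsilon$-DP estimator such that, for every density $f$,*

$$\mathbb E_f\|\hat f-f\|_1\le C\inf_m\Bigg\{\operatorname{dist}_1(f,V_m)+\sqrt{\frac{D_m+\gamma_m}n}+\frac{D_m+\gamma_m}{n\epsilon}\Bigg\},$$

*where $C$ is universal.*

*Proof.* See Appendix E.2.

Let $k\le d$, $\boldsymbol\beta\in(0,\infty)^k$ and $L>0$, and define $\bar\beta$ by $1/\bar\beta=\sum_i1/\beta_i$. Write $\nabla_vg=g(\cdot+v)-g$. The class $\mathcal N_d(\boldsymbol\beta,L)$ consists of the densities $f(x)=g(x_{j_1},\dots,x_{j_k})$ on $[0,1]^d$, for any distinct indices $j_1,\dots,j_k$ and any periodic $g$ such that

$$\big\|\nabla_{ue_i}^{\lfloor\beta_i\rfloor+1}g\big\|_1\le L|u|^{\beta_i}\qquad(u\in\mathbb R,\ 1\le i\le k).$$

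**Theorem 6.4.** *There is an $\epsilon$-DP estimator, depending only on $n,\epsilon,d$, whose maximal $L^1$ risk over each class $\mathcal N_d(\boldsymbol\beta,L)$ is at most*

$$C_{\boldsymbol\beta,L}\min\Bigg\{1,\ n^{-\frac{\bar\beta}{2\bar\beta+1}}+(n\epsilon)^{-\frac{\bar\beta}{\bar\beta+1}}+\sqrt{\frac{\log d}n}+\frac{\log d}{n\epsilon}\Bigg\}.$$

*Up to a constant depending only on $(\boldsymbol\beta,L)$, no $\epsilon$-DP estimator does better, even if it knows $(\boldsymbol\beta,L)$. The first two terms are also necessary under $\epsilon^2/2$-zCDP, and under $(\epsilon,\delta)$-DP with $\delta\le\epsilon$.*

*Proof.* See Appendix E.3.

**Comments.** The periodic Sobolev balls of Lalanne & Gadat (2024) lie in such classes, with $k=d$ and $\bar\beta=\beta/d$. For fixed $d$ and $\rho=\epsilon^2/2$, the squared rate is $n^{-2\beta/(2\beta+d)}+(n\sqrt\rho)^{-2\beta/(\beta+d)}$. This is their minimax rate, obtained here in $L^1$ rather than $L^2$, under pure privacy, and with no loss for adaptation.

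## References

- Acharya, J., Sun, Z., Zhang, H. Differentially private Assouad, Fano, and Le Cam. *ALT*, 2021.
- Aden-Ali, I., Ashtiani, H., Kamath, G. On the sample complexity of privately learning unbounded high-dimensional Gaussians. *ALT*, 2021.
- Afzali, M., Ashtiani, H., Bie, A., Kamath, G., Liu, P., Mouzakis, A., Singhal, V. Actually, all learnable distribution classes are privately learnable. arXiv:2610.28878, 2026.
- Asi, H., Ullman, J., Zakynthinou, L. From robustness to privacy and back. *ICML*, 2023.
- Baraud, Y., Birgé, L. Rho-estimators revisited: general theory and applications. *Ann. Statist.*, 2018.
- Baraud, Y., Birgé, L. Robust Bayes-like estimation: rho-Bayes estimation. *Ann. Statist.*, 2020.
- Barber, R. F., Duchi, J. Privacy and statistical risk: formalisms and minimax bounds. arXiv:1412.4451, 2014.
- Barron, A., Birgé, L., Massart, P. Risk bounds for model selection via penalization. *Probab. Theory Related Fields*, 1999.
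- Birgé, L. Approximation dans les espaces métriques et théorie de l'estimation. *Z. Wahrsch. Verw. Gebiete*, 1983.
- Birgé, L. Model selection via testing: an alternative to (penalized) maximum likelihood estimators. *Ann. Inst. H. Poincaré Probab. Statist.*, 2006.
- Bun, M., Kamath, G., Steinke, T., Wu, Z. S. Private hypothesis selection. *NeurIPS*, 2019.
- Bun, M., Steinke, T. Concentrated differential privacy: simplifications, extensions, and lower bounds. *TCC*, 2016.
- Butucea, C., Dubois, A., Kroll, M., Saumard, A. Local differential privacy: elbow effect in optimal density estimation and adaptation over Besov ellipsoids. *Bernoulli*, 2020.
- Cai, T. T., Chakraborty, A., Vuursteen, L. The cost of adaptation under differential privacy: optimal adaptive federated density estimation. arXiv:2512.14337, 2025.
- Canonne, C., Kamath, G., McMillan, A., Smith, A., Ullman, J. The structure of optimal private tests for simple hypotheses. *STOC*, 2019.
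- Dinur, I., Nissim, K. Revealing information while preserving privacy. *PODS*, 2003.
- Donoho, D., Liu, R. Geometrizing rates of convergence, II. *Ann. Statist.*, 1991.
- Duchi, J., Jordan, M., Wainwright, M. Minimax optimal procedures for locally private estimation. *JASA*, 2018.
- Dwork, C., McSherry, F., Nissim, K., Smith, A. Calibrating noise to sensitivity in private data analysis. *TCC*, 2006.
- Hardt, M., Talwar, K. On the geometry of differential privacy. *STOC*, 2010.
- Hopkins, S., Kamath, G., Majid, M., Narayanan, S. Robustness implies privacy in statistical estimation. *STOC*, 2023.
- Jia, Z., Polyanskiy, Y., Wu, Y. Entropic characterization of optimal rates for learning Gaussian mixtures. *COLT*, 2023.
- Lalanne, C., Gadat, S. Privately learning smooth distributions on the hypercube by projections. *ICML*, 2024.
- Lalanne, C., Garivier, A., Gribonval, R. About the cost of central privacy in density estimation. *TMLR*, 2023.
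- Le Cam, L. Convergence of estimates under dimensionality restrictions. *Ann. Statist.*, 1973.
- McSherry, F., Talwar, K. Mechanism design via differential privacy. *FOCS*, 2007.
- Nikol'skii, S. M. *Approximation of Functions of Several Variables and Imbedding Theorems*. Springer, 1975.
- Suresh, A. T. Robust hypothesis testing and distribution estimation in Hellinger distance. arXiv:2011.01848, 2020.
- Wasserman, L., Zhou, S. A statistical framework for differential privacy. *JASA*, 2010.
- Yang, Y., Barron, A. Information-theoretic determination of minimax rates of convergence. *Ann. Statist.*, 1999.

## A Proofs of Section 2

We prove Lemma 2.3. The function $\varphi$ is increasing and concave with $\varphi(0)=0$. Hence it is subadditive, and $t_\epsilon$ is a metric.

By homogeneity, $h_\epsilon$ does not depend on the dominating measure. By Minkowski's inequality, it is a metric provided that

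$$g(x,y)=\min\Big\{|x-y|,\sqrt{\epsilon|x^2-y^2|}\Big\}$$

satisfies the triangle inequality on $[0,\infty)$. The second term is the smaller one when $|x-y|>\epsilon(x+y)$, and there

$$|\partial_yg|=\frac{\epsilon y}{\sqrt{\epsilon|x^2-y^2|}}\le\frac y{x+y}\le1.$$

So $g$ is $1$-Lipschitz in each variable. This gives $g(x,y)\le g(x,z)+g(z,y)$ whenever $g(x,z)=|x-z|$ or $g(z,y)=|z-y|$. In the remaining case, use the triangle inequality for $\sqrt{\epsilon|x^2-y^2|}$.

The upper bounds on $h_\epsilon$ are immediate, and so is the bound $\sqrt2$ on both metrics. The bound $\epsilon h^2\le h_\epsilon^2$ follows from $(\sqrt p-\sqrt q)^2\le|p-q|$.

Finally, let $a=h_\epsilon(P,Q)$ and $u=\|P-Q\|_1$. By Cauchy–Schwarz, the set $\{|w|\le\epsilon\}$ contributes at most $2a$ to $u$. Its complement contributes at most $a^2/\epsilon$. If $a\le\epsilon$, then $t_\epsilon\le u\le3a$. Otherwise, $t_\epsilon^2\le\epsilon u\le3a^2$. ∎

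## B Proofs of Section 3

### B.1 Proof of Lemma 3.1

Write $\phi=\phi_{QQ'}$, $a=\Delta(Q,Q')$ and $b=\Delta(P,Q)$. We first show that

$$Q'\phi-Q\phi=a^2,\qquad Q\phi^2\le a^2,\qquad\int|p-q||\phi|\le2ab+b^2.\tag{2}$$

**Case $\Delta=h_\epsilon$.** The first relation is (1). The second follows from

$$q\phi^2\le(\sqrt q+\sqrt{q'})^2\,|w(q,q')|\,|\phi|=|q-q'|\,|\phi|.$$

For the third, let $E=\{|w(p,q)|\le\epsilon\}$. Outside $E$, we have $|p-q||\phi|\le\epsilon|p-q|$, which is the integrand of $b^2$ there. On $E$,

$$|p-q||\phi|\le(\sqrt p-\sqrt q)^2+2\sqrt q\,|\phi|\,|\sqrt p-\sqrt q|.$$

The first term is again the integrand of $b^2$. The second integrates over $E$ to at most $2ab$, by Cauchy–Schwarz.

**Case $\Delta=t_\epsilon$.** Put $c=\min\{\|Q-Q'\|_1,\epsilon\}$, so that $|\phi|\le c\le a$ and $Q'\phi-Q\phi=c\|Q-Q'\|_1=a^2$. The third integral is at most $c\|P-Q\|_1$. This is at most $b^2$ if $\|P-Q\|_1\ge\epsilon$, and at most $ab$ otherwise.

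**Conclusion.** From (2) and $|\phi|\le1$,

$$P\phi-\frac{Q\phi+Q'\phi}2\le-\frac{a^2}2+2ab+b^2,\qquad P\phi^2\le(a+b)^2.$$

Apply $e^z\le1+z+z^2$, valid for $|z|\le1$, to $z=(\phi-P\phi)/8$. By independence,

$$\frac1n\log\mathbb E_Pe^{T_{QQ'}}\le\frac18\Big(-\frac{a^2}2+2ab+b^2\Big)+\frac{(a+b)^2}{64}=\frac{-3a^2+18ab+9b^2}{64}.$$

Since $18ab\le a^2+81b^2$, this is at most $-a^2/32+3b^2/2$. ∎

### B.2 Proof of Theorem 3.3

Let $Q_1\in S$ be closest to $P$, and put $b=\Delta(P,Q_1)$. List $S$ as $Q_1,Q_2,\dots$ in order of increasing $a_j=\Delta(Q_1,Q_j)$. Thinness gives $j\le e^{Na_j^2}$. As $n\ge512N$,

$$\sum_{j\ge2}e^{-na_j^2/64}\le\sum_{j\ge2}j^{-8}<\frac1{240}.\tag{3}$$

For $u\ge0$, define

$$W=\sum_je^{T_{Q_1Q_j}},\qquad W_u=\sum_{j:\,a_j>u}e^{T_{Q_1Q_j}}.$$

We have $e^{\Gamma(Q_1)}\le W$ and $\Gamma(Q_j)\ge-T_{Q_1Q_j}$. Given the data, $Q_j$ is therefore drawn with probability at most $e^{\Gamma(Q_1)-\Gamma(Q_j)}\le We^{T_{Q_1Q_j}}$. Using $\min\{1,z\}\le\sqrt z$ and Cauchy–Schwarz,

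$$\mathbb P_P\big(\Delta(\hat P_S,Q_1)>u\big)\le\mathbb E_P\sqrt{WW_u}\le\sqrt{\mathbb E_PW\ \mathbb E_PW_u}.$$

Lemma 3.1 and (3) give

$$\mathbb E_PW\le\tfrac{241}{240}\,e^{3nb^2/2},\qquad\mathbb E_PW_u\le\tfrac1{240}\,e^{3nb^2/2-nu^2/64}.$$

The probability is thus at most $\frac1{15}\exp(3nb^2/2-nu^2/128)$. Take $u=14b+12\sqrt{\xi/n}$, for which $nu^2/128\ge3nb^2/2+\xi$, and apply the triangle inequality. ∎

## C Proofs of Section 4

We prove Lemma 4.2. Let $\mathcal R_0=\mathcal M$. While $\mathcal R_{j-1}$ is nonempty, choose $P_j\in\mathcal R_{j-1}$ with $r(P_j)\le2\inf_{\mathcal R_{j-1}}r$, and set

$$\mathcal R_j=\{P\in\mathcal R_{j-1}:\ \Delta(P,P_j)>r(P)+r(P_j)\}.$$

At each stage the chosen points are $r$-separated, hence $N$-thin. Since $\Delta$ is bounded, $N$-thin sets have bounded size, so the process stops. Let $S$ be the set of chosen points.

Every $P\in\mathcal M$ belongs to $\mathcal R_{j-1}\setminus\mathcal R_j$ for some $j$. For that $j$, we have $\Delta(P,P_j)\le r(P)+r(P_j)\le3r(P)$. ∎

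## D Proofs of Section 5

### D.1 Proof of Lemma 5.1

We build a distribution $\tilde P$ that is close to $P$ in total variation and has a bounded likelihood ratio with respect to $Q$. Privacy then takes us from $P$ to $\tilde P$, and a change of measure takes us from $\tilde P$ to $Q$.

**Splitting the distance.** Let

$$H=\{|p-q|\le\epsilon q/2\},\qquad\chi=\int_H\frac{(p-q)^2}q,\qquad\tau=\int_{H^c}|p-q|.$$

Recall that $|w|=|p-q|/(\sqrt p+\sqrt q)^2$. On $H$, we have $|w|\le\epsilon$ and $(\sqrt p+\sqrt q)^2\le5q$. On $H^c$,

$$(\sqrt p+\sqrt q)^2\le4q+2|p-q|\le10|p-q|/\epsilon,$$

so $|w|\ge\epsilon/10$. By (1),

$$h_\epsilon^2(P,Q)\ge\chi/5+\epsilon\tau/10.\tag{4}$$

**The intermediate distribution.** Let $m=\int_H(p-q)$. Then $|m|\le\epsilon/2$. Also $|m|\le\tau$, because $\int(p-q)=0$. Define

$$\tilde p=q+(p-q)\mathbf 1_H-mq.$$

It integrates to one, and $\tilde p=\Lambda q$ with $0\le\Lambda\le2$. Moreover,

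$$\|P-\tilde P\|_1\le\tau+|m|\le2\tau,\qquad\tilde P\Lambda=1+\operatorname{Var}_Q(\Lambda)\le1+\chi.$$

**Coupling.** A maximal coupling gives i.i.d. triples $(X_i,Y_i,Z_i)$ with $X_i\sim P$, $Y_i\sim\tilde P$ and $Z_i\in\{0,1\}$, such that $\mathbb EZ_i\le\tau$ and $X_i=Y_i$ whenever $Z_i=0$.

Let $g(\mathbf x)=\mathbb P(M(\mathbf x)\in A)$. Privacy gives $g(\mathbf X)\le e^{\epsilon\sum Z_i}g(\mathbf Y)$. The product $\boldsymbol\Lambda=\prod_i\Lambda(Y_i)$ is almost surely positive, so Cauchy–Schwarz yields

$$\big(\mathbb Eg(\mathbf X)\big)^2\le\mathbb E\big[e^{2\epsilon\sum Z_i}\boldsymbol\Lambda\big]\ \mathbb E\big[g(\mathbf Y)^2/\boldsymbol\Lambda\big].$$

The second factor is at most $Q^{\otimes n}g^2\le\mathbb P_Q(M\in A)$. The first is the $n$-th power of

$$\mathbb E\big[e^{2\epsilon Z_1}\Lambda(Y_1)\big]\le1+\chi+2(e^{2\epsilon}-1)\tau\le1+\chi+13\epsilon\tau\le1+130\,h_\epsilon^2(P,Q).$$

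Here we used $\epsilon\le1$ and then (4). ∎

### D.2 Proof of Theorem 5.3

Part 2 is Theorem 4.3 with $\xi=0$.

For part 1, let $F$ be finite and $r$-separated. The events $\{\hat P\in B(P,r(P))\}$, $P\in F$, are disjoint, and each has probability at least $3/4$ under its own $P$.

On $F$ we have $h_\epsilon\le\Delta$. Indeed, if $\Delta=t_\epsilon$ and $r\ge\epsilon$, distinct points of $F$ satisfy $t_\epsilon>\epsilon$. Hence $t_\epsilon=\sqrt{\epsilon\|\cdot\|_1}\ge h_\epsilon$ for these points. Lemma 5.2 now gives $|F\cap B(Q,s)|\le e^{780ns^2}$ for all $Q\in F$ and $s\ge0$. ∎

### D.3 Proofs of Corollaries 5.4, 5.5 and 5.6

**Corollary 5.4, lower bound.** Let the constant $r$ be attainable, and let $s\ge4r$. Points more than $s/2$ apart have disjoint balls of radius $r$. By Lemma 5.2, $\Pi(s)\le e^{780ns^2}$. Thus $\delta_{780n}\le4r$.

**Corollary 5.4, upper bound.** Let $N=n/700$ and $s_0>\delta_N$. Let $F\subset\mathcal M$ be finite with pairwise distances above $s_0$, and put $G(s)=\max_{Q\in F}|F\cap B(Q,s)|$. Then $G(s)=1$ for $s\le s_0$.

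For $s>s_0$, take a maximal subset of $F\cap B(Q,s)$ with pairwise distances above $s/2$. It has at most $\Pi(s)\le e^{Ns^2}$ points, and the balls of radius $s/2$ around them cover $F\cap B(Q,s)$. Hence $G(s)\le e^{Ns^2}G(s/2)$, and by iteration $G(s)\le e^{4Ns^2/3}$.

So all such sets $F$ are $4N/3$-thin, and their sizes are bounded. A maximal one, $S$, satisfies $h_\epsilon(P,S)\le s_0$ on $\mathcal M$. Since $512\cdot4N/3\le n$, Theorem 3.3 with $\xi=0$ gives $R_{n,\epsilon}\le15s_0$. Let $s_0$ decrease to $\delta_N$. ∎

**Corollary 5.5.** The lower bound is Lemma 5.2. For the upper bound, $\mathcal M$ is $N^*$-thin. Theorem 3.3 with $S=\mathcal M$ and $\xi=0$ shows that $\hat P_S=P$ with probability at least $14/15$. ∎

**Corollary 5.6.** For the upper bound, take the set $S\subset\mathcal M$ built above, with $s_0=\sqrt{\xi/n}$. By Theorem 3.3, $h_\epsilon(\hat P_S,P)\le27\sqrt{\xi/n}$ with probability at least $1-e^{-\xi}$.

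For the lower bound, suppose that the error $z$ is guaranteed, and let $P,Q\in\mathcal M$ satisfy $\ell(P,Q)>2z$. Apply Lemma 5.1 to the event $\{\ell(\hat P,P)\le z\}$:

$$(1-e^{-\xi})^2\le e^{130nh_\epsilon^2(P,Q)-\xi}.$$

As $\xi>2$, this gives $130nh_\epsilon^2(P,Q)\ge0.85\,\xi$, so $h_\epsilon(P,Q)>\frac1{13}\sqrt{\xi/n}$. Therefore $\omega_\ell(\frac1{13}\sqrt{\xi/n})\le2z$. ∎

### D.4 Proof of Theorem 5.7

**Part 1.** Taking $\mathbf y=\mathbf x$ shows that $\|\hat P-P\|_1\le r(P)$ with probability at least $3/4$. Use the metric $\Delta=\sqrt{\epsilon\|\cdot\|_1}\ge h_\epsilon$. As in Appendix D.2, the radius $\sqrt{\epsilon r}$ is $780n$-admissible. Lemma 4.2 provides $S$.

**Part 2.** For $Q\in S$, define

$$\sigma_{\mathbf y}(Q)=\inf\Big\{u+\frac\kappa n\mathrm{ham}(\mathbf y,\mathbf z):\ \mathbf z\in\mathcal X^n,\ u\ge0,\ \mathbb P\big(\|\hat P(\mathbf z)-Q\|_1\le u\big)\ge\frac9{10}\Big\}.$$

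This is universally measurable in $\mathbf y$, since its strict sublevel sets are analytic. One observation moves it by at most $\kappa/n$. Draw $Q$ with probability proportional to $e^{-\lambda\sigma_{\mathbf y}(Q)}$, where $\lambda=n\epsilon/(2\kappa)$. By Lemma 2.2, this is $\epsilon$-DP.

Fix $\mathbf x\in G_P$ and $\mathbf y$, and put $\eta=r(P)+\frac\kappa n\mathrm{ham}(\mathbf x,\mathbf y)$. The choice $\mathbf z=\mathbf y$ gives $\sigma_{\mathbf y}(Q)\le\|P-Q\|_1+\eta$. Conversely, two events of probability at least $9/10$ intersect, so any feasible $(u,\mathbf z)$ satisfies

$$\|P-Q\|_1\le u+r(P)+\frac\kappa n\mathrm{ham}(\mathbf x,\mathbf z)\le u+\frac\kappa n\mathrm{ham}(\mathbf y,\mathbf z)+\eta.$$

Hence $\sigma_{\mathbf y}(Q)\ge\|P-Q\|_1-\eta$.

Let $Q_1\in S$ be closest to $P$, at distance $b$. List $S$ by increasing $a_j=\|Q_j-Q_1\|_1$, so that $j\le e^{\lambda a_j/8}$. If $a_j>4(b+\eta)$, then $Q_j$ is drawn with probability at most

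$$e^{-\lambda(a_j-2b-2\eta)}\le e^{-\lambda a_j/2}\le j^{-4}.$$

Since $\sum_{j\ge2}j^{-4}<1/10$, the output is within $5b+4\eta$ of $P$ with probability at least $9/10$. ∎

## E Proofs of Section 6

### E.1 Proofs of Theorem 6.1 and Corollary 6.2

**Theorem 6.1.** At most $e^z$ indices satisfy $\gamma_m\le z$. So the minimum defining $r(P)$ is attained at some $m(P)$, and $\inf r>0$.

Let $F$ be finite and $r$-separated, let $Q\in F$, and suppose that $F'=F\cap B(Q,s)$ has at least two points. Separation gives $r(P)<s$ for every $P\in F'$, including $Q$. Hence $\gamma_{m(P)}<Ns^2$, and $m(\cdot)$ takes at most $e^{Ns^2}$ values on $F'$.

For each value $m$, the set $\{P\in F':m(P)=m\}$ is $r_m$-separated. It lies within distance $2s$ of each of its points, so it has at most $e^{4Ns^2}$ elements. Thus $|F'|\le e^{5Ns^2}$.

The last claim follows from Theorem 5.3, because $512\cdot5\cdot780<2\cdot10^6$. ∎

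**Corollary 6.2.** For $j\ge1$, let $\mathcal M^{(j)}$ be the union of the $\mathcal M_\theta$ with $r_\theta\le2^j/\sqrt n$, discarding empty unions. A finite subset of $\mathcal M^{(j)}$ lies in one such $\mathcal M_\theta$. By Theorem 5.3, the constant $2^j/\sqrt n$ is therefore $780n$-admissible on $\mathcal M^{(j)}$.

Apply Theorem 6.1 with $\gamma_j=j$. Since $\sqrt{j/(780n)}\le2^j/\sqrt n$, the merged radius is at most $2\max\{r_\theta,n^{-1/2}\}$ on $\mathcal M_\theta$. Theorem 5.3 concludes. ∎

### E.2 Proof of Theorem 6.3

Take $\Delta=t_\epsilon$ and $N=n/2560$, and let every $\mathcal M_m$ be the set of all densities. Let $v_f$ be a closest point to $f$ in $V_m$, and put

$$b_m(f)=\|f-v_f\|_1,\qquad\eta_m=\varphi^{-1}\big(\sqrt{D_m/N}\big),\qquad r_m(f)=\varphi\big(b_m(f)+\eta_m\big).$$

**Each $r_m$ is $N$-admissible.** Let $F$ be finite and $r_m$-separated. Since $\varphi$ is increasing and subadditive, distinct $f,g\in F$ satisfy

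$$\|f-g\|_1>b_m(f)+b_m(g)+2\eta_m,\qquad\text{hence}\qquad\|v_f-v_g\|_1>2\eta_m.$$

Fix $g\in F$, and suppose that $F'=\{f\in F:\|f-g\|_1\le u\}$ has at least two points. Then $u>2\eta_m$, and $\|v_f-v_g\|_1<2u-2\eta_m$ for all $f\in F'$. The balls of radius $\eta_m$ in $V_m$ around the points $v_f$ are disjoint, and lie in a ball of radius $2u$. Comparing volumes,

$$\log|F'|\le D_m\log\frac{2u}{\eta_m}\le\frac{D_mu}{\eta_m}=Nu\min\{\eta_m,\epsilon\}\le N\varphi(u)^2.$$

So $F$ is $N$-thin.

**Conclusion.** By Theorems 6.1 and 4.3, there is an $\epsilon$-DP estimator such that, with probability at least $1-e^{-\xi}$, for all $m$,

$$t_\epsilon(\hat f,f)\le57\max\Big\{r_m(f),\sqrt{\gamma_m/N},\sqrt{\xi/n}\Big\}.$$

Since $\varphi^{-1}(y)=\max\{y,y^2/\epsilon\}$, we have $\varphi^{-1}(57y)\le57^2\varphi^{-1}(y)$. Thus, on the same event,

$$\|\hat f-f\|_1\le C\Bigg(b_m(f)+\sqrt{\frac{D_m+\gamma_m+\xi}n}+\frac{D_m+\gamma_m+\xi}{n\epsilon}\Bigg).$$

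Integrate over $\xi$ and use $D_m\ge1$. ∎

### E.3 Proof of Theorem 6.4

Constants here depend only on $(\boldsymbol\beta,L)$. Put

$$\eta=\min\Big\{1,\max\big\{n^{-\bar\beta/(2\bar\beta+1)},(n\epsilon)^{-\bar\beta/(\bar\beta+1)}\big\}\Big\},\qquad K_i=\big\lceil\eta^{-1/\beta_i}\big\rceil.$$

**Upper bound.** For $m\in\{0,1,\dots\}^d$, let $V_m$ be the real trigonometric polynomials of degree at most $m_j$ in $x_j$. Then $D_m=\prod_j(2m_j+1)$. Set

$$\gamma_m=1+\sum_{j:\,m_j>0}(m_j+\log d).$$

These weights satisfy $\sum_me^{-\gamma_m}=e^{-1}\big(1+\frac1{d(e-1)}\big)^d\le1$. We use the estimator of Theorem 6.3.

The anisotropic Jackson inequality (Nikol'skii, 1975, Chapter 5) states that any $g$ as in the definition of $\mathcal N_d(\boldsymbol\beta,L)$ is within $L^1$-distance $C\sum_iK_i^{-\beta_i}$ of a trigonometric polynomial of degrees at most $K_1,\dots,K_k$. Take $m_{j_i}=K_i$, and $m_j=0$ for the other indices. Then

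$$\operatorname{dist}_1(f,V_m)\le C\eta,\qquad D_m+\gamma_m\le C\big(\eta^{-1/\bar\beta}+\log d\big).$$

If $\eta<1$, both $\sqrt{\eta^{-1/\bar\beta}/n}$ and $\eta^{-1/\bar\beta}/(n\epsilon)$ are at most $\eta$, which gives the stated sum. The risk is also always at most $2$.

**Lower bound: the first two terms.** We use Assouad's method, as in Acharya et al. (2021). Under each of the three privacy notions, the output laws on neighboring datasets are within total variation $3\epsilon$. For zCDP this follows from Pinsker's inequality. By coupling the samples, and separately by data processing, the output laws under $P$ and $Q$ are within total variation

$$\min\Big\{\tfrac32n\epsilon\|P-Q\|_1,\ \sqrt n\,h(P,Q)\Big\}.\tag{5}$$

Fix a nonzero smooth $\psi$ with compact support in $(0,1)^k$, with $\int\psi=0$ and $|\psi|\le1$. Divide $[0,1]^k$ into $D=\prod_iK_i\ge\eta^{-1/\bar\beta}$ boxes with side lengths $1/K_i$. Let $\psi_z$ be $\psi$ transported to box $z$, keeping its height. For $\sigma\in\{\pm1\}^D$, put

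$$g_\sigma=1+c\eta\sum_z\sigma_z\psi_z.$$

Since $K_i\le2\eta^{-1/\beta_i}$,

$$\big\|\nabla_{ue_i}^{\lfloor\beta_i\rfloor+1}g_\sigma\big\|_\infty\le Cc\eta\min\big\{1,(K_i|u|)^{\lfloor\beta_i\rfloor+1}\big\}\le C'c|u|^{\beta_i}.$$

So these densities belong to the class when $c\le1/6$ is small enough.

Flipping one sign changes the density by $2c\eta\|\psi\|_1/D$ in $L^1$, and by at most $2c^2\eta^2/D$ in $h^2$. By the choice of $\eta$, either $n\eta^2\le D$ or $n\epsilon\eta\le D$. In both cases (5) is at most $1/2$.

For uniformly random $\sigma$, the expected $L^1$ error over each box is therefore at least a quarter of $2c\eta\|\psi\|_1/D$. Summing over the boxes gives a risk of at least $c\eta\|\psi\|_1/2$.

**Lower bound: the last two terms.** Let $d\ge2$, and set

$$\zeta=\min\Big\{1,\max\Big\{\sqrt{\tfrac{\log d}n},\tfrac{\log d}{n\epsilon}\Big\}\Big\},\qquad f_j(x)=1+c\zeta\cos(2\pi x_j)\quad(1\le j\le d).$$

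For small $c<1/780$, these densities belong to the class. Their pairwise $L^1$ distances are at least $c\zeta/2$, by the inequality $\|\cdot\|_1\ge\|\cdot\|_2^2/\|\cdot\|_\infty$. By Lemma 2.3,

$$n\,h_\epsilon^2(f_j,1)\le n\min\{c^2\zeta^2,c\epsilon\zeta\}\le c\log d.$$

If an $\epsilon$-DP estimator had error at most $c\zeta/5$ with probability $3/4$ under every $f_j$, Lemma 5.2 would give $d\le d^{780c}<d$. Its maximal risk is therefore at least $c\zeta/20$.

The larger of $\eta$ and $\zeta$ has the order stated in the theorem. ∎
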